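\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
\newcommand{\fin}{\ \rule{2mm}{2mm}\medskip}

\begin{document}
\title{Hardy spaces and Poisson semigroups\\ on arbitrary domains and measure spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $-L$ generate a strongly continuous semigroup of contractions on $L^1$ of a $\sigma$-finite measure space. We prove that the maximal function of the Poisson semigroup $e^{-tL^{1/2}}$ is integrable if and only if its Littlewood--Paley function is. The Hardy space so obtained has an atomic decomposition and is in duality with the $BMO$ norm of the semigroup. All constants are absolute. No metric, doubling property, kernel estimate, symmetry or curvature condition is assumed. The result therefore applies to real elliptic divergence operators on every open set, under the Dirichlet or the Neumann condition, and to every Riemannian manifold. It contains both the Fefferman--Stein equivalence on $\RR^n$, with constants independent of $n$, and Davis's inequality for martingales. We also obtain the John--Nirenberg inequality, a multiplier theorem and an interpolation theorem.

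\smallskip
MSC 2020 Classification numbers: 42B30, 42B25, 47D07, 60G46
\end{abstract}

\tableofcontents

\section{Introduction}

Let $P_t=e^{-t(-\Delta)^{1/2}}$ be the Poisson semigroup of $\RR^n$. For $f\in L^1(\RR^n)$, put
\begin{equation}\label{fg}
f^*(x)=\sup_{t>0}|P_tf(x)|,\qquad
g(f)(x)=\left(\int_0^\infty |t\partial_tP_tf(x)|^2\,\frac{dt}t\right)^{1/2}.
\end{equation}
It is a basic fact of the Fefferman--Stein theory \cite{FS} that $f^*$ and $g(f)$ are integrable for the same functions $f$. These functions form the space $H^1(\RR^n)$. Its dual is $BMO$, and its elements are sums of atoms \cite{Co,La}. The counterpart for martingales is Davis's inequality \cite{Da}, which holds for every filtration.

Auscher and Russ \cite{AR} carried this theory over to a strongly Lipschitz domain $\Omega$, with the Laplacian replaced by a divergence operator $L$ whose heat kernel satisfies Gaussian and H\"older estimates. They identified the space defined by the Poisson maximal function of $L$ with one of two atomic spaces, according to the boundary condition, and described it by square functions. Their paper is one of the sources of the theory of Hardy spaces adapted to an operator \cite{DY,AMR,HM,HLMMY}, in which the atoms and the space $BMO$ are allowed to depend on $L$. In that theory, maximal characterizations were proved by Hofmann and Mayboroda \cite{HM} for complex divergence operators on $\RR^n$, and by Song and Yan \cite{SY1,SY2} for non-negative self-adjoint operators with Gaussian upper bounds. See \cite{LZ} for a recent extension.

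All these results take place inside a metric space with a doubling measure, and use the decay of the semigroup away from the diagonal. They do not apply to the Neumann Laplacian of a general open set, or to the Laplace--Beltrami operator of a general manifold. For $1<p<\infty$, on the other hand, Stein \cite{St} proved the $L^p$ estimates for $f^*$ and $g(f)$ for every symmetric diffusion semigroup, with no geometry at all. This leads to the following question: {\it does the Fefferman--Stein theory at $p=1$ need any geometry?}

Several partial answers are known. Meyer \cite{Mey} and Varopoulos \cite{Va} developed a probabilistic $H^1$, where the maximal and square functions are those of a martingale on path space rather than (\ref{fg}). Measure preserving flows can be treated by transference from the line \cite{CW,CT}. Junge and Mei \cite{JM} studied a space $BMO$ defined by the semigroup alone, and Mei \cite{Me1,Me2} proved duality theorems with square function spaces under additional hypotheses, among them non-negative curvature. There is also negative evidence. On Damek--Ricci spaces, the Hardy spaces defined by the Poisson maximal function, the heat maximal function and the Riesz transform are all different \cite{MMVV}.

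We show that for the Poisson semigroup the answer is no. If $(e^{-tL})_{t\ge0}$ is {\it any} strongly continuous contraction semigroup on {\it any} $\sigma$-finite $L^1$ space and $P_t=e^{-tL^{1/2}}$, then
\[
\norm{f^*}_1\ \sim\ \norm{g(f)}_1+\lim_{t\to\infty}\norm{P_tf}_1\qquad (f\in L^1),
\]
with absolute constants. The atomic decomposition and the $H^1$--$BMO$ duality hold in the same generality. We know of no earlier proof of this equivalence on a general manifold, nor on $\RR^n$ with constants independent of $n$.

The classical proofs pass from vertical lines to cones and then use Whitney coverings. Our substitute is the following observation. The functions $\sup_{s\ge t}|P_sf|$ and $g(P_tf)$ both decrease with $t$, and both are subsolutions of the evolution equation of a positive semigroup. Any integrable function with these two properties is almost invariant under that semigroup at most scales, and lies below a summable series of Poisson bumps (Lemma \ref{envelope}). These bumps take the place of Whitney cubes. Three other ingredients are borrowed. Dividing a square by the running maximum comes from the proofs of Davis's inequality by Garsia \cite{Ga} and Burkholder \cite{Bu}. The monotonicity (\ref{harnack}) of the Poisson semigroup was exploited in \cite{Me1,JM}. The passage from a square function to atoms follows the pattern of tent spaces \cite{CMS}.

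The paper is arranged as follows. Section 2 contains the definitions, the two main theorems, their proofs and some consequences. Section 3 deals with divergence operators on open sets and compares our space with that of \cite{AR}. The elementary kernel estimates are proved in an appendix.

\section{Hardy spaces for a contraction semigroup on $L^1$}

From now on, $(X,\mu)$ is a $\sigma$-finite measure space and functions are complex valued. We write $\langle f,b\rangle=\int fb\,d\mu$ and take adjoints with respect to this pairing. Positive operators are extended to non-negative measurable functions by monotone limits. We agree that $0/0=0$, and that $c/0=\infty$ if $c>0$. The letter $C$ stands for an absolute constant, and $C_m$ for a constant depending only on $m$.

\subsection{Hardy spaces: definitions}

Let $T_t=e^{-tL}$ be a strongly continuous semigroup of contractions on $L^1=L^1(X,\mu)$. Fix a strongly continuous semigroup $(S_t)$ of positive contractions on $L^1$ such that
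\[
|T_tf|\le S_t|f|\qquad (t>0,\ f\in L^1).
\]
Such a semigroup always exists, by a theorem of Kipnis \cite{Ki} and Kubokawa \cite{Ku}. When $T_t$ is positive, which is the main case, one takes $S_t=T_t$. Set
\begin{equation}\label{subor}
\eta_t(s)=\frac{t\,e^{-t^2/4s}}{2\sqrt\pi\,s^{3/2}},\qquad
P_t=\int_0^\infty\eta_t(s)T_s\,ds,\qquad Q_t=\int_0^\infty\eta_t(s)S_s\,ds .
\end{equation}
Each $\eta_t$ is a probability density, and $(P_t)$ and $(Q_t)$ are strongly continuous contraction semigroups with $|P_tf|\le Q_t|f|$. The generator of $(P_t)$ is $-\Lambda$, where $\Lambda=L^{1/2}$ (\cite{Yo}, Chapter IX). For almost every $x$, the function $t\mapsto P_tf(x)$ is smooth on $]0,\infty[$. This fact and the next lemma are proved in Appendix A.

\begin{lemma}\label{kernel}
Let $m\ge0$ be an integer, $f\in L^1$ and $t,h>0$. Then
\begin{align}
&Q_s|f|\le \frac st\,Q_t|f| &&\text{if } s\ge t,\label{harnack}\\
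&|t^m\partial_t^m\eta_t|\le C_m\eta_h &&\text{if } 2h\le t\le 5h,\label{eta}\\
&\norm{t^m\Lambda^mP_tf}_1\le C_m\norm f_1.\label{analytic}
\end{align}
If $w\ge0$ and $|f|^2/w$ are integrable, then
\begin{equation}\label{CS}
|T_tf|^2\le S_tw\cdot S_t\big(|f|^2/w\big),\qquad |P_tf|^2\le Q_tw\cdot Q_t\big(|f|^2/w\big).
\end{equation}
\end{lemma}

For $f\in L^1$, define $f^*$ and $g(f)$ by (\ref{fg}). For $m\ge1$, put
\[
g_m(f)=\left(\int_0^\infty|t^m\partial_t^mP_tf|^2\,\frac{dt}t\right)^{1/2},
\]
so that $g=g_1$. Let $L^1_0$ be the closed subspace of those $f\in L^1$ for which $\norm{P_tf}_1\to0$ as $t\to\infty$.

\paragraph{Definition of $H^1$:} A function $f\in L^1_0$ belongs to $H^1$ if $f^*\in L^1$, and its norm is $\norm{f^*}_1$. Since $|f|\le f^*$, this is a Banach space contained in $L^1$.

\paragraph{Definition of atoms:} For $w\ge0$, write $\norm\psi_w=\left(\int|\psi|^2/w\,d\mu\right)^{1/2}$. A function $a$ is an atom if there are $r>0$, a function $\gamma\ge0$ with $\norm\gamma_1\le1$, and $\phi$ in the domain of $\Lambda$ such that, with $w=Q_r\gamma$,
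\[
a=\Lambda\phi,\qquad \norm a_w\le1,\qquad \norm\phi_w\le r .
\]
We let $\norm f_{at}$ be the infimum of $\sum|\lambda_j|$ over all expansions $f=\sum\lambda_ja_j$ in $L^1$, where the $a_j$ are atoms.

\medskip
On $\RR^n$, with $\gamma$ concentrated near a point $y$, the weight $w$ is comparable to $r(r+|x-y|)^{-n-1}$. The size condition then describes a molecule of width $r$ centered at $y$, and the relation $a=\Lambda\phi$ plays the part of the vanishing mean. In general, the Cauchy--Schwarz inequality gives
\begin{equation}\label{L1w}
\norm\psi_1\le\norm w_1^{1/2}\norm\psi_w ,
\end{equation}
so that $\norm a_1\le 1$ and $\norm\phi_1\le r$. If $w=Q_r\gamma$, then (\ref{harnack}) and (\ref{CS}) give
\begin{equation}\label{slow}
Q_tw\le\Big(1+\frac tr\Big)w,\qquad \norm{P_t\psi}_w^2\le\Big(1+\frac tr\Big)\norm\psi_w^2 .
\end{equation}

\paragraph{Definition of the $BMO$ norms:} For $b\in L^\infty$ and $2\le q<\infty$, set
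\[
\norm b_{BMO_q}=\sup_{t>0}\norm{Q_t^*\big(|b-P_t^*b|^q\big)}_\infty^{1/q},\qquad \norm b_{BMO}=\norm b_{BMO_2}.
\]
When $P_t=Q_t$ is symmetric, $\norm b_{BMO}$ is one of the seminorms of \cite{JM}.

\subsection{Statement of the main results}

\begin{theorem}\label{main}
For every $f\in L^1_0$, the following quantities, finite or not, are comparable with absolute constants:
\begin{itemize}
\item[$(a)$] $\norm{f^*}_1$;
\item[$(b)$] $\norm{g(f)}_1$;
\item[$(c)$] $\norm f_{at}$;
\item[$(d)$] $\sup\{|\langle f,b\rangle|;\ b\in L^\infty,\ \norm b_{BMO}\le1\}$;
\item[$(e)$] the infimum of $\sum_{j\in\ZZ}\norm{\gamma_j}_1$ over the sequences of functions $\gamma_j\ge0$ such that
\[
|P_tf|\le\sum_{j:\ 2^{j+2}>t}Q_{2^j}\gamma_j\quad\text{for all }t>0 .
\]
\end{itemize}
Moreover, if $f\in L^1$ and either $f^*$ or $g(f)$ is integrable, then $f$ is the sum of a $P_t$-invariant function and of an element of $H^1$.
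\end{theorem}

Since $g$ does not see invariant functions, the equivalence displayed in the introduction follows. Condition $(e)$ replaces the non-tangential maximal function, as will be seen in Section 3.

\begin{theorem}\label{dual}
Let $b\in L^\infty$, and let $N(b)$ be the norm of the functional $f\mapsto\langle f,b\rangle$ on $H^1$. Then, for $2\le q<\infty$,
\[
N(b)\le C\norm b_{BMO},\qquad \norm b_{BMO_q}\le Cq\,N(b).
\]
Every functional of norm at most one on $H^1$ is the weak$^*$ limit of a net of bounded functions with $\norm b_{BMO}\le C$.
\end{theorem}

Thus the dual of $H^1$ is the weak$^*$ completion of $L^\infty$ under the $BMO$ seminorm. The estimate $\norm b_{BMO_q}\le Cq\norm b_{BMO}$ is the John--Nirenberg inequality for the semigroup.

\subsection{Envelopes}

\begin{definition}
An envelope is a family $(W(t))_{t>0}$ of non-negative functions such that $\norm W=\sup_t\norm{W(t)}_1<\infty$ and
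\begin{equation}\label{env}
W(t+h)\le W(t),\qquad W(t+h)\le Q_hW(t)\qquad (t,h>0).
\end{equation}
For $k\in\ZZ$, we write $W_k=W(2^k)$ and $d_k=W_k-W_{k+1}$.
\end{definition}

Note that $d_k\ge0$ and $\sum_k\norm{d_k}_1\le\norm W$.

\begin{lemma}\label{envelope}
Let $W$ be an envelope.
\begin{itemize}
\item[$(a)$] If $0<h\le2^k$, then $\norm{Q_hW_k-W(2^k+h)}_1\le\norm{d_k}_1$ and $\norm{Q_hW_k-W_k}_1\le2\norm{d_k}_1$.
\item[$(b)$] $\norm{\sup_kQ_{2^k}W_k}_1\le3\norm W$.
\item[$(c)$] If $\norm{W(t)}_1\to0$ as $t\to\infty$, then $W_{k+1}\le3\sum_{j\ge k}Q_{2^j}d_j$ for all $k$.
\end{itemize}
\end{lemma}

\noindent{\bf Proof:} The function $Q_hW_k-W(2^k+h)$ is non-negative, and its integral is at most $\norm{W_k}_1-\norm{W_{k+1}}_1=\norm{d_k}_1$. Since $0\le W_k-W(2^k+h)\le d_k$, assertion $(a)$ follows.

Write $Q=Q_{2^k}$. We have $W_{k+1}\le QW_k$ by (\ref{env}), and $Q^2\le2Q$ by (\ref{harnack}). Hence
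\begin{align*}
QW_k=Qd_k+QW_{k+1}&\le Qd_k+Q^2W_k\\
&=Qd_k+Q^2d_k+Q^2W_{k+1}\le3Qd_k+Q_{2^{k+1}}W_{k+1}.
\end{align*}
By iteration, for $k\le K$,
\begin{equation}\label{telescope}
W_{k+1}\le Q_{2^k}W_k\le3\sum_{k\le j<K}Q_{2^j}d_j+Q_{2^K}W_K .
\end{equation}
So $\sup_{k\le K}Q_{2^k}W_k$ has integral at most $3(\norm W-\norm{W_K}_1)+\norm{W_K}_1\le 3\norm W$. Letting $K\to\infty$ gives $(b)$. Under the assumption of $(c)$, the last term of (\ref{telescope}) tends to $0$ in $L^1$, which gives $(c)$.\fin

We shall use two envelopes. The first one is
\begin{equation}\label{Wmax}
W(t)=\sup_{s\ge t}|P_sf| .
\end{equation}
It satisfies (\ref{env}), because $|P_{s+h}f|\le Q_h|P_sf|\le Q_hW(t)$ for $s\ge t$, and $\norm W=\norm{f^*}_1$. The second one is
\begin{equation}\label{Wsq}
G(t)=g(P_tf)=\left(\int_t^\infty(s-t)|\partial_sP_sf|^2\,ds\right)^{1/2}.
\end{equation}
It decreases with $t$, is bounded by $g(f)$, and tends to $0$ at infinity wherever $g(f)$ is finite. Let $\xi$ be a unit vector of $L^2(s\,ds)$ with compact support in $]0,\infty[$. Then
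\[
\left|\int_0^\infty\xi(s)\,\partial_sP_{s+t+h}f\;s\,ds\right|=\left|P_h\int_0^\infty\xi(s)\,\partial_sP_{s+t}f\;s\,ds\right|\le Q_hG(t).
\]
Taking the supremum over a countable dense set of such $\xi$ yields $G(t+h)\le Q_hG(t)$. Thus $G$ satisfies (\ref{env}) for every $f\in L^1$, and it is an envelope when $g(f)\in L^1$.

\subsection{Square functions and maximal functions}

\begin{proposition}\label{maxsquare}
For all $f\in L^1$ and $m\ge1$, one has $\norm{g_m(f)}_1\le C_m\norm{f^*}_1$.
\end{proposition}

The proof rests on a pointwise estimate. It bounds the time derivatives of $P_t\phi$ by the defect in the Cauchy--Schwarz inequality (\ref{CS}) and by the lack of invariance of a majorant of $\phi$.

\begin{lemma}\label{variance}
Let $|\phi|\le w\in L^1$ and $h>0$. Set
\[
D=Q_h\Big(\frac{|\phi|^2}{w}\Big)-\frac{|P_h\phi|^2}{Q_hw}\ge0,\qquad
\rho=|Q_hw-w|+\frac1h\int_0^h|Q_sw-w|\,ds .
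\]
Then, for $m\ge1$ and $2h\le t\le5h$,
\[
|t^m\partial_t^mP_t\phi|\le C_m\Big(Q_h\rho+(Q_hw\cdot D)^{1/2}\Big).
\]
\end{lemma}

\noindent{\bf Proof:} We work at a fixed point $x$ outside a null set. Put $\phi_s=T_s\phi(x)$, $w_s=S_sw(x)$ and $c=P_h\phi(x)/Q_hw(x)$. Then $|c|\le1$, and $|\phi_s|\le w_s$ for almost every $s$. Expanding the square and using (\ref{CS}), we find
\[
\int_0^\infty\frac{|\phi_s-cw_s|^2}{w_s}\,\eta_h(s)\,ds=\int_0^\infty\frac{|\phi_s|^2}{w_s}\,\eta_h(s)\,ds-\frac{|P_h\phi(x)|^2}{Q_hw(x)}\le D(x).
\]
By (\ref{eta}) and the Cauchy--Schwarz inequality, at the point $x$,
\[
|t^m\partial_t^mP_t\phi-c\,t^m\partial_t^mQ_tw|\le C_m\int_0^\infty|\phi_s-cw_s|\,\eta_h(s)\,ds\le C_m(Q_hw\cdot D)^{1/2}.
\]
It remains to bound $t^m\partial_t^mQ_tw$. Since $Q_{t+s}w-Q_tw=Q_t(Q_sw-w)$, the fundamental theorem of calculus gives
\[
h\,\partial_t^mQ_tw=\partial_t^{m-1}Q_t(Q_hw-w)-\int_0^h\partial_t^mQ_t(Q_sw-w)\,ds .
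\]
Applying (\ref{eta}) to both terms, we get $|t^m\partial_t^mQ_tw|\le C_mQ_h\rho$.\fin

We now prove Proposition \ref{maxsquare}. Assume that $f^*\in L^1$, let $W$ be the envelope (\ref{Wmax}), and put $u_k=P_{2^k}f$. Apply Lemma \ref{variance} with $h=2^k$, $\phi=u_k$ and $w=W_k$, and call $D_k$ and $\rho_k$ the resulting functions. Note that $P_hu_k=u_{k+1}$.

When $\tau\in[3h,6h]$, we have $P_\tau f=P_tu_k$ with $t=\tau-h\in[2h,5h]$. As $k$ varies, these intervals cover $]0,\infty[$. Therefore
\begin{equation}\label{pointwise}
g_m(f)\le C_m\sum_kQ_{2^k}\rho_k+C_m\Big(\sup_kQ_{2^k}W_k\Big)^{1/2}\Big(\sum_kD_k\Big)^{1/2}.
\end{equation}
By Lemma \ref{envelope}, $\sum_k\norm{\rho_k}_1\le4\norm{f^*}_1$ and $\norm{\sup_kQ_{2^k}W_k}_1\le3\norm{f^*}_1$.

To estimate $D_k$, set $E_k=\int|u_k|^2/W_k\,d\mu$, so that $0\le E_k\le\norm{f^*}_1$. Since $|u_{k+1}|\le W_{k+1}\le Q_{2^k}W_k$, we have
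\[
\frac{|u_{k+1}|^2}{W_{k+1}}-\frac{|u_{k+1}|^2}{Q_{2^k}W_k}\le Q_{2^k}W_k-W_{k+1}.
\]
We integrate, using Lemma \ref{envelope}, $(a)$, and the fact that $Q_{2^k}$ is a contraction. This gives
\[
\int D_k\,d\mu\le E_k-\int\frac{|u_{k+1}|^2}{Q_{2^k}W_k}\,d\mu\le E_k-E_{k+1}+\norm{d_k}_1 .
\]
Hence $\sum_k\norm{D_k}_1\le2\norm{f^*}_1$. Integrating (\ref{pointwise}) and applying the Cauchy--Schwarz inequality ends the proof.\fin

\subsection{Carleson estimates and atomic decomposition}

For a measurable function $F=(F_t)_{t>0}$ on $X\times]0,\infty[$ with $\int_\ep^R\norm{F_t}_1dt<\infty$, put
\[
\Pi_{\ep,R}F=\int_\ep^R\Lambda P_tF_t\,dt .
\]
The first inequality below is the form taken here by the Carleson measure estimate for bounded functions.

\begin{lemma}\label{carleson}
Let $r>0$, and let $w\ge0$ be measurable and finite almost everywhere, with $Q_hw\le(1+h/r)w$ for all $h>0$. Then, for all $\beta\in L^\infty$,
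\begin{equation}\label{carl}
\int_0^{8r}\!\!\int|t\partial_tP_t^*\beta|^2\,w\,d\mu\,\frac{dt}t\le C\int|\beta|^2w\,d\mu .
\end{equation}
Consequently, for $0<\ep<R\le8r$,
\begin{equation}\label{piw}
\norm{\Pi_{\ep,R}F}_w^2\le C\int_\ep^R\norm{F_t}_w^2\,\frac{dt}t .
\end{equation}
\end{lemma}

\noindent{\bf Proof:} We have $\int\partial_t\eta_t(s)\,ds=0$ and $|T_s^*\beta|^2\le S_s^*|\beta|^2$ (see Appendix A). For $2h\le t\le5h$, it follows from (\ref{eta}) that
\begin{align*}
|t\partial_tP_t^*\beta|^2&=\left|\int_0^\infty t\partial_t\eta_t(s)\,(T_s^*\beta-P_h^*\beta)\,ds\right|^2\\
&\le C\int_0^\infty|T_s^*\beta-P_h^*\beta|^2\eta_h(s)\,ds\le C\big(Q_h^*|\beta|^2-|P_h^*\beta|^2\big).
\end{align*}
Assume that $N=\int|\beta|^2w\,d\mu$ is finite. For $k\in\ZZ$, put $h_k=2^kr$, $\beta_k=P_{h_k}^*\beta$ and $N_k=\int|\beta_k|^2w\,d\mu$. Then $N_k\le\int|\beta|^2Q_{h_k}w\,d\mu\le(1+2^k)N$. Apply the previous inequality to $\beta_k$ with $h=h_k$, and integrate against $w$. We obtain
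\[
\int_{3h_k}^{6h_k}\!\!\int|\tau\partial_\tau P_\tau^*\beta|^2\,w\,d\mu\,\frac{d\tau}\tau\le C\big((1+2^k)N_k-N_{k+1}\big).
\]
Summation over $k\le1$ gives (\ref{carl}). Next,
\[
|\langle\Pi_{\ep,R}F,\beta\rangle|\le\int_\ep^R\!\!\int|F_t|\,|t\partial_tP_t^*\beta|\,d\mu\,\frac{dt}t\le C\left(\int_\ep^R\norm{F_t}_w^2\frac{dt}t\right)^{1/2}N^{1/2}
\]
whenever the right-hand side of (\ref{piw}) is finite. Since $\beta\in L^\infty$ is arbitrary, (\ref{piw}) follows.\fin

\begin{proposition}\label{synthesis}
Let $W$ be an envelope with $\norm{W(t)}_1\to0$, and let $F$ satisfy
\[
e=\sum_{k\in\ZZ}\int_{2^{k+1}}^{2^{k+2}}\norm{F_t}_{W_k}^2\,\frac{dt}t<\infty .
\]
Then $\Pi_{\ep,R}F$ converges in $L^1$ as $\ep\to0$ and $R\to\infty$. The limit and all the functions $\Pi_{\ep,R}F$ have atomic norm at most $C(e\norm W)^{1/2}$.
\end{proposition}

\noindent{\bf Proof:} By (\ref{L1w}), $\Pi_{\ep,R}F$ is well defined. Set
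\[
\gamma_j=3d_j,\qquad w_j=Q_{2^j}\gamma_j,\qquad V(t)=\sum_{j:\ 2^{j+3}>t}w_j .
\]
If $2^{k+1}\le t<2^{k+2}$, the last sum runs over $j\ge k-1$, so $W_k\le V(t)$ by Lemma \ref{envelope}, $(c)$. Split $F$ into the pieces
\[
F^j_t=\frac{w_j}{V(t)}\,F_t\quad\text{for }t<2^{j+3},\qquad F^j_t=0\quad\text{for }t\ge2^{j+3}.
\]
Then $\sum_jF^j=F$ and $\sum_j|F^j|=|F|$. With $e_j=\int_0^\infty\norm{F_t^j}_{w_j}^2dt/t$, we have
\[
\sum_je_j=\int_0^\infty\!\!\int\frac{|F_t|^2}{V(t)}\,d\mu\,\frac{dt}t\le e .
\]
Hence the numbers $\lambda_j=(e_j\norm{\gamma_j}_1)^{1/2}$ satisfy $\sum_j\lambda_j\le(3e\norm W)^{1/2}$.

Fix $j$ with $\lambda_j>0$, and put $r=2^j$. We can write $\Pi_{\ep,R}F^j=\Lambda\phi$ with $\phi=\int_\ep^RP_tF_t^j\,dt$. By (\ref{slow}) and Lemma \ref{carleson},
\[
\norm\phi_{w_j}\le3\int_0^{8r}\norm{F_t^j}_{w_j}dt\le Cr\,e_j^{1/2},\qquad \norm{\Pi_{\ep,R}F^j}_{w_j}\le Ce_j^{1/2}.
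\]
Thus $\Pi_{\ep,R}F^j$ is $C\lambda_j$ times an atom associated with $r$ and $\gamma_j/\norm{\gamma_j}_1$. The same estimates, applied on small intervals near $0$, show that $\phi$ and $\Pi_{\ep,R}F^j$ converge for the norm $\norm\cdot_{w_j}$, and so in $L^1$. As $\Lambda$ is closed, the limit of $\Pi_{\ep,R}F^j$ is again $C\lambda_j$ times an atom.

Finally, $\Pi_{\ep,R}F=\sum_j\Pi_{\ep,R}F^j$, and the $j$-th term has $L^1$ norm at most $C\lambda_j$. We may therefore pass to the limit term by term.\fin

\begin{proposition}\label{squareatom}
Let $f\in L^1$ with $g(f)\in L^1$. There is a $P_t$-invariant function $f_\infty\in L^1$ such that $\norm{f-f_\infty}_{at}\le C\norm{g(f)}_1$.
\end{proposition}

\noindent{\bf Proof:} Put $F_t=t\Lambda P_tf$, and let $G$ be given by (\ref{Wsq}). Since
\[
G_k^2-G_{k+1}^2\ge2^k\int_{2^{k+1}}^\infty|\partial_sP_sf|^2\,ds,
\]
we have
\begin{equation}\label{blocks}
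\int_{2^{k+1}}^{2^{k+2}}|F_t|^2\,\frac{dt}t\le4(G_k^2-G_{k+1}^2)\le8\,G_k(G_k-G_{k+1}).
\end{equation}
Also, $\norm{G(t)}_1\to0$ by dominated convergence. So Proposition \ref{synthesis} applies with $W=G$, $\norm W\le\norm{g(f)}_1$ and $e\le8\norm{g(f)}_1$.

The derivative of $(I+2t\Lambda)P_{2t}f$ is $-4t\Lambda^2P_{2t}f$, whence
\begin{equation}\label{calderon}
4\,\Pi_{\ep,R}F=(I+2\ep\Lambda)P_{2\ep}f-(I+2R\Lambda)P_{2R}f .
\end{equation}
The first term on the right tends to $f$ in $L^1$ as $\ep\to0$. This is clear on the domain of $\Lambda$, and extends to $L^1$ by (\ref{analytic}). Hence $(I+2R\Lambda)P_{2R}f$ has a limit $f_\infty$ in $L^1$, and $\norm{f-f_\infty}_{at}\le C\norm{g(f)}_1$. By (\ref{analytic}), $\Lambda(I+2R\Lambda)P_{2R}f\to0$. So $\Lambda f_\infty=0$, that is, $f_\infty$ is invariant.\fin

\subsection{The maximal function of an atom}

We use the Hopf--Dunford--Schwartz theorem (\cite{DS}, Section VIII.7) in the following form. Let $(R_t)$ be a strongly continuous semigroup of positive contractions on $L^1(\nu)$ with $R_t1\le1$. If $1<p\le2$ and $q=p/(p-1)$, then the operator
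\[
Mv=\sup_{t>0}\frac1t\int_0^tR_s|v|\,ds
\]
has norm at most $Cq$ on $L^p(\nu)$.

\begin{lemma}\label{hopf}
\begin{itemize}
\item[$(a)$] Let $w=Q_r\gamma$ with $\gamma\ge0$ and $\norm\gamma_1\le1$. Let $1<p\le2$, $q=p/(p-1)$, and $\psi=vw$ with $\int|v|^pw\,d\mu\le1$. Then $\norm{\sup_{t\le r}Q_t|\psi|}_1\le Cq$.
\item[$(b)$] If $\phi$ is in the domain of $\Lambda$, then $\norm{\sup_{s\ge t}|P_s\Lambda\phi|}_1\le C\norm\phi_1/t$.
\end{itemize}
\end{lemma}

\noindent{\bf Proof:} By (\ref{slow}), $Q_t$ preserves the class of functions that vanish on $\{w=0\}$. Let $d\nu=w\,d\mu$, a measure of total mass at most $1$, and put
\[
R_tv=e^{-t/r}\,w^{-1}Q_t(vw).
\]
This is a strongly continuous semigroup of positive contractions on $L^1(\nu)$, and $R_t1\le1$ by (\ref{slow}). According to (\ref{harnack}), $Q_t\le2Q_s$ when $t/2\le s\le t$. Hence, for $t\le r$,
\[
Q_t|\psi|\le\frac4t\int_0^tQ_s|\psi|\,ds\le C\,w\,Mv .
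\]
Since $\int Mv\,d\nu\le\norm{Mv}_{L^p(\nu)}\le Cq$, assertion $(a)$ follows.

For $(b)$, (\ref{analytic}) allows us to write $P_s\Lambda\phi=\int_s^\infty\Lambda^2P_\sigma\phi\,d\sigma$. The supremum is thus at most $\int_t^\infty|\Lambda^2P_\sigma\phi|\,d\sigma$, and we apply (\ref{analytic}) again.\fin

\begin{proposition}\label{atommax}
If $\norm f_{at}<\infty$, then $f\in H^1$, $\norm{f^*}_1\le C\norm f_{at}$, and $\norm{\sup_{s\ge t}|P_sf|}_1\to0$ as $t\to\infty$.
\end{proposition}

\noindent{\bf Proof:} Let $a=\Lambda\phi$ be an atom associated with $r$ and $w$. Apply Lemma \ref{hopf}, $(a)$, with $p=2$ and $v=a/w$, and Lemma \ref{hopf}, $(b)$, with $\norm\phi_1\le r$. We get $\norm{a^*}_1\le C$ and $\norm{\sup_{s\ge t}|P_sa|}_1\le Cr/t$. Now sum over the atoms of an expansion of $f$, using dominated convergence for the last assertion.\fin

\subsection{Proof of Theorems \ref{main} and \ref{dual}}

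\paragraph{Quantities $(a)$, $(b)$, $(c)$ and the last assertion of Theorem \ref{main}:} Let $f\in L^1$. If $f^*\in L^1$, then $g(f)\in L^1$ by Proposition \ref{maxsquare}. If $g(f)\in L^1$, then $f-f_\infty\in H^1$ by Propositions \ref{squareatom} and \ref{atommax}. In particular $P_tf\to f_\infty$ in $L^1$, so $f_\infty=0$ when $f\in L^1_0$. For $f\in L^1_0$, the three propositions therefore give
\[
\norm{g(f)}_1\le C\norm{f^*}_1,\qquad\norm f_{at}\le C\norm{g(f)}_1,\qquad\norm{f^*}_1\le C\norm f_{at}.
\]

\paragraph{Quantity $(e)$:} It is clearly at least $\norm{f^*}_1$. Conversely, let $f\in H^1$. By Proposition \ref{atommax}, the envelope (\ref{Wmax}) tends to $0$ in $L^1$. Lemma \ref{envelope}, $(c)$, shows that $\gamma_j=3d_j$ is an admissible choice, and $\sum_j\norm{\gamma_j}_1\le3\norm{f^*}_1$.

\paragraph{The inequality $N(b)\le C\norm b_{BMO}$:} Atomic expansions converge in $L^1$ and $b$ is bounded. So it is enough to estimate $\langle a,b\rangle$ when $a=\Lambda\phi$ is an atom, associated with $r$ and $w=Q_r\gamma$. Write
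\[
\langle a,b\rangle=\langle a,b-P_r^*b\rangle+\langle\Lambda P_r\phi,b\rangle .
\]
The modulus of the first term is at most
\[
\norm a_w\left(\int\gamma\,Q_r^*\big(|b-P_r^*b|^2\big)\,d\mu\right)^{1/2}\le\norm b_{BMO}.
\]
For the second term, observe that $\norm{P_t^*(b-P_t^*b)}_\infty\le\norm b_{BMO}$ for all $t$, and that
\[
\Lambda P_r\phi=\sum_t\Lambda(P_{2t}-P_{4t})\phi=\sum_t(I-P_t)P_t\,\big[\Lambda P_t(I+P_t)\phi\big],
\]
where $t$ runs over the numbers $2^kr$ with $k\ge-1$. By (\ref{analytic}), the bracket has $L^1$ norm at most $Cr/t$. Hence $|\langle\Lambda P_r\phi,b\rangle|\le C\norm b_{BMO}$.

\paragraph{The inequality $\norm b_{BMO_q}\le CqN(b)$:} Take $r$, $\gamma$, $w$, $v$ and $\psi=vw$ as in Lemma \ref{hopf}, $(a)$, and put $f=(I-P_r)\psi$. Then $\norm\psi_1\le1$, and $f=\Lambda\phi$ with $\phi=\int_0^rP_s\psi\,ds$ and $\norm\phi_1\le r$. For $t\le r$, we have $|P_tf|\le Q_t|\psi|+2Q_r|\psi|$. Both parts of Lemma \ref{hopf} then show that $f\in H^1$ and $\norm{f^*}_1\le Cq$. Consequently,
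\[
\left|\int v\,(b-P_r^*b)\,w\,d\mu\right|=|\langle f,b\rangle|\le Cq\,N(b).
\]
The supremum over $v$ gives $\int\gamma\,Q_r^*(|b-P_r^*b|^q)\,d\mu\le(CqN(b))^q$. It remains to take the supremum over $\gamma$ and $r$.

\paragraph{Quantity $(d)$ and the end of the proof:} We have just seen that $(d)$ is at most $C\norm{f^*}_1$. Conversely, let $f\in L^1$ and $t_1,\dots,t_l>0$. Choose measurable functions $\beta_i$ such that $\sum_i|\beta_i|\le1$ and $\sum_i\beta_iP_{t_i}f=\max_i|P_{t_i}f|$. The bounded function $b=\sum_iP_{t_i}^*\beta_i$ satisfies
\[
\langle f,b\rangle=\norm{\max_i|P_{t_i}f|}_1,\qquad N(b)\le1 .
\]
Hence $\norm b_{BMO}\le C$. Letting the $t_i$ exhaust the positive rationals, we obtain
\[
\norm{f^*}_1\le\sup\{|\langle f,b\rangle|;\ b\in L^\infty,\ \norm b_{BMO}\le C\}.
\]
This completes the proof of Theorem \ref{main}. The set of these functions $b$ is absolutely convex, so the last assertion of Theorem \ref{dual} follows from the bipolar theorem.\fin

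\subsection{Some consequences}\label{consequences}

We begin with the endpoint case of Stein's theorem on multipliers of Laplace transform type. The reduction to $g_2$ is the one in \cite{St}. For a functional calculus on semigroup $BMO$ spaces under a curvature condition, see \cite{FMS}.

\begin{proposition}\label{multiplier}
Let $\kappa\in L^\infty(0,\infty)$ and $f\in H^1$. Then $\int_\ep^R\kappa(s)\Lambda P_sf\,ds$ converges in $H^1$ as $\ep\to0$ and $R\to\infty$, and the limit has norm at most $C\norm\kappa_\infty\norm{f^*}_1$.
\end{proposition}

The choice $\kappa(s)=s^{-2i\tau}/\Gamma(1-2i\tau)$ shows that the imaginary powers $L^{i\tau}$ are bounded on $H^1$.

\medskip
\noindent{\bf Proof:} The truncated integral $f_{\ep,R}$ belongs to $L^1_0$. By Hardy's inequality,
\[
g(f_{\ep,R})^2\le\norm\kappa_\infty^2\int_0^\infty t\left(\int_{t+\ep}^{t+R}|\partial_s^2P_sf|\,ds\right)^2dt\le\norm\kappa_\infty^2\,g_2(f)^2 .
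\]
Proposition \ref{maxsquare} and Theorem \ref{main} give the bound. By dominated convergence, the $L^1$ norm of $g(f_{\ep,R})$ tends to $0$ when $\ep$ and $R$ both tend to $0$, or both to $\infty$. This is the Cauchy criterion in $H^1$.\fin

The next result shows that $H^1$ is large enough to serve as an endpoint for interpolation. We assume that $S_t1\le1$ for all $t$, so that our semigroups are strongly continuous and contractive on $L^2$ as well.

\begin{proposition}\label{interpolation}
Assume that $S_t1\le1$. Let $U$ be a sublinear operator on $L^2$ such that $\norm{Uf}_2\le\norm f_2$ on $L^2$ and $\norm{Uf}_1\le\norm{f^*}_1$ on $H^1\cap L^2$. If $1<p<2$, $f\in L^1\cap L^2$ and $\norm{P_tf}_2\to0$, then
\[
\norm{Uf}_p\le\frac C{2-p}\norm{g(f)}_p .
\]
\end{proposition}

It is known that $\norm{g(f)}_p$ is bounded by a multiple of $\norm f_p$ for $1<p<\infty$ (\cite{St} for symmetric diffusion semigroups, \cite{Xu} for regular contractions). So $U$ satisfies an $L^p$ estimate. With $U=I$, one sees that the constant in the reverse Littlewood--Paley inequality stays bounded as $p\to1$.

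\medskip
\noindent{\bf Proof:} We may assume that $g(f)\in L^p$. Let $F$ and $G$ be as in the proof of Proposition \ref{squareatom}, and fix $\lambda>0$. Put
\[
I(\lambda)=\int_{\{g(f)>\lambda/2\}}g(f)\,d\mu,\qquad J(\lambda)=\int\min(g(f),\lambda)^2\,d\mu .
\]
Since $Q_h1\le1$, the family $W(t)=(G(t)-\lambda/2)_+$ is an envelope. It satisfies $\norm W\le I(\lambda)$ and $\norm{W(t)}_1\to0$.

For $2^{k+1}\le t<2^{k+2}$, let $F_t^1=F_t{\bf 1}_{\{G_k>\lambda\}}$ and $F^2_t=F_t-F^1_t$. On $\{G_k>\lambda\}$ we have $G_k\le2W_k$. By (\ref{blocks}), Proposition \ref{synthesis} applies to $F^1$ with $e\le16I(\lambda)$. Hence $\Pi_{\ep,R}F^1$ has $H^1$ norm at most $CI(\lambda)$. Next, (\ref{blocks}) gives $\int_0^\infty\norm{F_t^2}_2^2\,dt/t\le4J(\lambda)$. Lemma \ref{carleson}, with $w=1$ and $r$ large, then yields $\norm{\Pi_{\ep,R}F^2}_2^2\le CJ(\lambda)$.

Let $\psi=U(\Pi_{\ep,R}F)$. Using $(y-\lambda)_+\le y^2/4\lambda$, we obtain
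\[
\int(|\psi|-\lambda)_+\,d\mu\le CI(\lambda)+C\lambda^{-1}J(\lambda).
\]
Multiply by $p(p-1)\lambda^{p-2}$ and integrate in $\lambda$. The result is $\norm\psi_p^p\le C(2-p)^{-1}\norm{g(f)}_p^p$. Finally, $4\Pi_{\ep,R}F\to f$ in $L^2$, by (\ref{calderon}) and the $L^2$ form of (\ref{analytic}). We conclude with Fatou's lemma.\fin

\begin{remark}
Theorem \ref{main} contains Davis's inequality. Let $\mathbb E_0,\dots,\mathbb E_N=I$ be the conditional expectations of an increasing filtration on a probability space. Following a classical construction (see \cite{St}), take $0<\theta_1<\dots<\theta_N$ and $L=\sum_k\theta_k^2(\mathbb E_k-\mathbb E_{k-1})$. Then $e^{-tL}$ is a convex combination of the $\mathbb E_k$. Assume that $\mathbb E_0f=0$, and let all the ratios $\theta_{k+1}/\theta_k$ tend to infinity. With dominated convergence,
\[
f^*\to\max_k|\mathbb E_kf|,\qquad g(f)\to\frac12\Big(\sum_k|\mathbb E_kf-\mathbb E_{k-1}f|^2\Big)^{1/2}.
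\]
The martingale equivalence is false for exponents $p<1$ \cite{BG}. Hence Theorem \ref{main} has no analogue with uniform constants below $p=1$.
\end{remark}

\section{Divergence operators on arbitrary open sets}

Let $\Omega$ be a non-empty open subset of $\RR^n$. Let $A$ be a bounded measurable real matrix on $\Omega$, not necessarily symmetric, with $A(x)\xi\cdot\xi\ge\delta|\xi|^2$ for some $\delta>0$. Denote by $L$ the operator associated with the form $\int_\Omega A\nabla u\cdot\overline{\nabla v}$ on $W^{1,2}_0(\Omega)$ (Dirichlet condition) or on $W^{1,2}(\Omega)$ (Neumann condition).

In both cases, $e^{-tL}$ and its adjoint are positive and contract the $L^\infty$ norm (\cite{Ou}, Chapter 4). So $e^{-tL}$ extends to a strongly continuous semigroup of positive contractions on $L^1(\Omega)$, and we may take $S_t=T_t$ in Section 2. This proves the following.

\begin{theorem}\label{domains}
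Under either boundary condition, Theorems \ref{main} and \ref{dual} and Propositions \ref{multiplier} and \ref{interpolation} hold for $P_t=Q_t=e^{-tL^{1/2}}$ on $\Omega$. The constants do not depend on $n$, $\Omega$ or $A$.
\end{theorem}

The same conclusion holds, for the same reason, for the Laplace--Beltrami operator of a Riemannian manifold, for graph Laplacians and for the Ornstein--Uhlenbeck operator.

In \cite{AR}, the space $H^1_{max,L}(\Omega)$ is defined by the integrability of the non-tangential maximal function
\[
f^*_L(x)=\sup_{t>0}\ \mathop{\rm ess\,sup}_{y\in\Omega,\ |y-x|<t}|P_tf(y)| .
\]
Condition $(e)$ of Theorem \ref{main} shows that this is our space as soon as the Poisson kernel has the usual upper bound.

\begin{proposition}\label{nontangential}
Let $k_t(z)=t(t+|z|)^{-n-1}$. Assume that $P_t$ has a kernel with $p_t(x,y)\le c_0k_t(x-y)$ for all $t>0$. Then, for all $f\in L^1(\Omega)$,
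\[
\norm{f^*}_1\le\norm{f^*_L}_1\le c\norm{f^*}_1,
\]
where $c$ depends only on $n$ and $c_0$. Thus $H^1=H^1_{max,L}(\Omega)$.
\end{proposition}

\noindent{\bf Proof:} The first inequality follows from Lebesgue's differentiation theorem. Assume that $f^*\in L^1$. The kernel bound excludes non-zero invariant functions in $L^1$, so $f\in H^1$ by Theorem \ref{main}. Take $\gamma_j$ as in $(e)$, with $\sum_j\norm{\gamma_j}_1\le3\norm{f^*}_1$, and extend them by zero. If $|y-x|<t<2^{j+2}$, then $k_{2^j}(y-z)\le5^{n+1}k_{2^j}(x-z)$ for all $z$. Hence
\[
f^*_L\le5^{n+1}c_0\sum_jk_{2^j}*\gamma_j ,
\]
and it suffices to integrate.\fin

By (\ref{subor}), the hypothesis follows from a Gaussian upper bound for the heat kernel. It therefore holds on every open set under the Dirichlet condition (\cite{Ou}, Chapter 6). It is also part of the assumptions under which \cite{AR} identifies $H^1_{max,L}(\Omega)$ with the classical spaces $H^1_r(\Omega)$ and $H^1_z(\Omega)$. Under the Neumann condition on a general open set there is no such bound, and Theorem \ref{domains} does not need one.

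\begin{remark}
Our results have the following limits. A complex matrix $A$ does not in general give a contraction semigroup on $L^1$, and such operators are not covered. One cannot replace $P_t$ by $T_t$ in the definition of $f^*$: for translations on the line, $\sup_t|T_tf|$ is integrable only when $f=0$. By \cite{MMVV}, neither the heat maximal function nor the Riesz transform can be added to the list of Theorem \ref{main}, even for the Laplace--Beltrami operator of a Damek--Ricci space.
\end{remark}

\section*{Appendix A: Kernel estimates}
\addcontentsline{toc}{section}{Appendix A: Kernel estimates}

\paragraph{Pointwise values.} If $f\in L^1$, the continuous map $s\mapsto T_sf$ has a jointly measurable version, and $\int_0^\infty|T_sf(x)|\min(1,s^{-3/2})\,ds$ is finite for almost every $x$. Each $t$-derivative of $\eta_t(s)$ is $O(\min(1,s^{-3/2}))$, locally uniformly in $t>0$. So (\ref{subor}) defines $P_tf(x)$ as a smooth function of $t$, which can be differentiated under the integral sign. In particular, suprema over $t$ may be taken over the rationals. The same applies to $Q_t$.

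For the adjoints, consider the contractions ${\cal T}\Phi=\int_0^\infty T_s\Phi_s\,ds$ and ${\cal S}\Phi=\int_0^\infty S_s\Phi_s\,ds$ from $L^1(X\times]0,\infty[)$ to $L^1(X)$. For $\beta\in L^\infty(X)$, we understand $T_s^*\beta(x)$ and $S_s^*\beta(x)$ as the values at $(x,s)$ of ${\cal T}^*\beta$ and ${\cal S}^*\beta$. These functions are bounded and jointly measurable, and integrating them against $\eta_t(s)\,ds$ gives $P_t^*\beta$ and $Q_t^*\beta$. Moreover, $|{\cal T}^*\beta|\le{\cal S}^*|\beta|$ and ${\cal S}^*1\le1$.

\paragraph{Proof of Lemma \ref{kernel}.} The function $t\mapsto\eta_t(s)/t$ is decreasing, which gives (\ref{harnack}). By induction, $t^m\partial_t^m\eta_t(s)=\pi_m(t^2/s)\,\eta_t(s)$ for some polynomial $\pi_m$. Since $\eta_t(s)=2e^{-3t^2/16s}\eta_{t/2}(s)$, we obtain
\[
|t^m\partial_t^m\eta_t|\le C_m\eta_{t/2}.
\]
This implies $|t^m\Lambda^mP_tf|\le C_mQ_{t/2}|f|$, and so (\ref{analytic}). It also implies (\ref{eta}), because $\eta_{t/2}\le\frac52\eta_h$ when $2h\le t\le5h$.

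Finally, let $S$ be a positive operator. For each rational $\ep>0$, the inequality $2|f|\le\ep w+\ep^{-1}|f|^2/w$ gives
\[
2S|f|\le\ep\,Sw+\ep^{-1}S(|f|^2/w).
\]
Optimizing in $\ep$ at each point yields $(S|f|)^2\le Sw\cdot S(|f|^2/w)$, whence (\ref{CS}). With $S={\cal S}^*$ and $w=1$, the same argument gives $|T_s^*\beta|^2\le S_s^*|\beta|^2$, as used in Lemma \ref{carleson}.\fin

\end{document}
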